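\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\hM}{\hat M}
\newcommand{\hg}{\hat g}
\newcommand{\hf}{\hat f}
\newcommand{\hp}{\hat p}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ISD}{ISD}

\title{Sharp asymptotics of Ricci flow\\ at asymptotically conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

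\begin{document}
\maketitle

\begin{abstract}
We determine the rate at which a Ricci flow approaches an asymptotically conical shrinker occurring as one of its tangent flows. In logarithmic time $s$, the difference has a nonzero leading term of order $s^{-1/(\ell-2)}$, with $\ell\ge3$ rational, or of order $e^{-\lambda s}$, unless it vanishes to infinite order. No change of coordinates improves these rates. The estimates hold on a fixed neighborhood of the singularity up to the singular time, where the metric has a conical point. The flow need not be closed or complete. The proof uses a modulated DeTurck gauge in which the reduced equation is a perturbed analytic gradient flow.
\end{abstract}

\tableofcontents

\section{Introduction}

When a singularity has a unique tangent flow, one would like to know the first correction to this model and the size of the region that it describes. These data connect the blow-up to the geometry left at the singular time. We obtain both for Ricci flow singularities modeled on asymptotically conical (AC) shrinkers.

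Most uniqueness theorems for tangent flows descend from the work of Simon \cite{Sim}. For Ricci flow, closed shrinkers were treated by Sun--Wang \cite{SW} and Chan--Ma--Zhang \cite{CMZ}, round cylinders by Colding--Minicozzi \cite{CM} and Fang--Li \cite{FLb}, and cylinders over compact Einstein manifolds by Li \cite{Lib}. For mean curvature flow, Chodosh--Schulze \cite{CS} proved uniqueness of AC tangent flows and showed that the final time slice has a conical singularity.

Exact rates are known for closed shrinkers. Choi--Lai \cite{CL} proved exponential convergence in the integrable case, and Li \cite[Theorem~1.6]{Lia} classified the rates in general, following Choi--Hung \cite{CH}. For AC shrinkers, Stolarski \cite{Sto} constructed closed flows with a prescribed model. Shin \cite{Shin} and Kim--Ozuch \cite{KO} studied the formation of the four-dimensional Feldman--Ilmanen--Knopf (FIK) singularity, and Chen--Hallgren--Lavoyer \cite{CHL} studied K\"ahler--Ricci flows. Song \cite{Song} found the leading term of rescaled mean curvature flows that are entire graphs of time-integrable size over an AC shrinker.

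The work closest to ours is that of Li--Yan--Zhang \cite{LYZb}. Throughout, $(\hM^n,\hg,\hf)$, $n\ge3$, is a complete connected non-Gaussian AC shrinker, with
\[
 \Ric_{\hg}+\nabla^2\hf=\tfrac12\hg,\qquad \dd\nu=(4\pi)^{-n/2}e^{-\hf}\dd V_{\hg},\qquad \nu(\hM)=1.
\]
Let $(M,g(t))$ be a closed Ricci flow with first singular time $0$. Let $z$ be a time-zero point of its completion \cite{FLa}, and let $f(t)$ be the potential of the conjugate heat kernel based at $z$. If $\varphi_t$ is the flow of $-\nabla f(t)$, the modified flow is $g^z(s)=e^s\varphi_t^*g(t)$, $f^z(s)=\varphi_t^*f(t)$, where $t=-e^{-s}$. Suppose $\hg$ generates one tangent flow at $z$. Then \cite[Theorem~1.2]{LYZb} gives an embedding $\psi:\hM\to M$ such that, for $s\ge j\gg1$,
\begin{equation}\label{eq:LYZ}
 [\psi^*g^z(s)-\hg]_m+[\psi^*f^z(s)-\hf]_m\le Ce^{\hf/2}s^{-\gamma}\quad\text{on }\{\hf\le c\log j\}.
\end{equation}
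Here $[u]_m=\sum_{k\le m}|\nabla^ku|$, $0<\gamma<\vartheta/(1-2\vartheta)$ and $0<c<2\gamma$, where $\vartheta$ is the exponent in their \L ojasiewicz--Simon inequality.

We replace this upper bound by the exact rate, enlarge the radius of the domain from $\sqrt{\log s}$ to $e^{s/2}$, and remove the assumption that $M$ is closed. Fix a minimum point $\hp$ of $\hf$ and a smooth function $r\ge1$ on $\hM$ that equals the cone radius outside a compact set. Put $\Omega_B=\{r\le B\}$.

\begin{Definition}\label{def:local}
A smooth Ricci flow $(M^n,g(t))_{-T\le t<0}$, possibly incomplete, has the \emph{local tangent flow} $\hg$ if there are a constant $A$, numbers $\tau_i\searrow0$ and $B_i\to\infty$, and embeddings $\iota_i:\Omega_{B_i}\to M$ such that, with $g_i(t)=\tau_i^{-1}\iota_i^*g(\tau_it)$:
\begin{itemize}
\item[(T1)] $g_i(-1)\to\hg$ in $C^\infty_{\rm loc}(\hM)$;
\item[(T2)] for each $B>A$ and all large $i$, $r^2|\Rm_{g_i(t)}|\le A$ on $\{A\le r\le B\}\times[-1,0)$;
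\item[(T3)] for each $i$ and all large $j$, $\iota_j(\hp)\in\iota_i(\Omega_A)$.
\end{itemize}
\end{Definition}

Condition (T2) takes the place of pseudolocality, and (T3) says that all rescalings are taken at the same singularity. The conditions hold in the setting of \eqref{eq:LYZ}. They also hold for complete flows, with bounded curvature on compact time intervals, whose rescalings at a fixed point subconverge to $\hg$; see Lemma~\ref{lem:examples}.

Write $L=\Delta_{\hf}+2\Rm$ for the stability operator on symmetric two-tensors, and $\ISD=\ker L\cap\ker\Div_{\hf}\subset L^2(\nu)$.

\begin{Theorem}[Main result]\label{thm:main}
Suppose $(M,g(t))$ has the local tangent flow $\hg$. There are $s_0\ge1$ and a smooth family of embeddings $\Theta_s:\Omega_{e^{(s-s_0)/2}}\to M$, $s\ge s_0$, such that the points $\Theta_{-\log\tau_j}^{-1}(\iota_j(\hp))$ stay bounded as $j\to\infty$, and $h(s)=e^s\Theta_s^*g(-e^{-s})-\hg$ satisfies
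\begin{equation}\label{eq:main}
 r^m|\nabla^mh(s)|\le C_m\,\omega(s-2\log r)\quad\text{on }\Omega_{e^{(s-s_0)/2}},\qquad m\ge0.
\end{equation}
Here exactly one of the following cases occurs.
\begin{itemize}
\item[\rm(i)] $\omega(s)=s^{-1/(\ell-2)}$, and $h(s)/\omega(s)\to a$ in $C^\infty_{\rm loc}$ for some nonzero $a\in\ISD$. The number $\ell\ge3$ is rational and lies in a finite set depending only on $\hg$.
\item[\rm(ii)] $\omega(s)=e^{-\lambda s}$ with $\lambda>0$, and $h(s)/\omega(s)\to a$ in $C^\infty_{\rm loc}$ for some nonzero $a\in L^2(\nu)$ with $La=-\lambda a$ and $\Div_{\hf}a=0$.
\item[\rm(iii)] For every $\lambda>0$, one can choose $s_0$ and $\Theta_s$ so that \eqref{eq:main} holds with $\omega(s)=e^{-\lambda s}$.
\end{itemize}
In cases {\rm(i)} and {\rm(ii)} the rate is optimal in every gauge. Namely, let $s_j\to\infty$, and let $\Theta_j'$ be embeddings into $M$ of domains exhausting $\hM$, with $\Theta_j'(\hp)$ in the image of $\Theta_{s_j}$. Then $\bigl(e^{s_j}\Theta_j'^*g(-e^{-s_j})-\hg\bigr)/\omega(s_j)$ does not tend to zero in $C^2_{\rm loc}$.
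\end{Theorem}

In particular, the rescalings converge to $\hg$ along every sequence of scales. The convergence is exponential if $\ISD=0$. This applies to every flow with the four-dimensional FIK tangent flow, by Naff--Ozuch \cite{NO}; see \cite[Section~1]{LYZa}.

The domain in \eqref{eq:main} has a fixed size in the original flow, so the estimate survives at time zero. Let $g_C=\dd\rho^2+\rho^2g_\Sigma$ be the asymptotic cone of $\hg$.

\begin{Corollary}\label{cor:cone}
In the setting of Theorem~\ref{thm:main}, there are a compact set $\mathcal S\subset M$, a neighborhood $\mathcal U$ of $\mathcal S$, and a time-independent diffeomorphism $\Upsilon:(0,\rho_0)\times\Sigma\to\mathcal U\setminus\mathcal S$ with the following properties. Put $\rho=0$ on $\mathcal S$. For $t$ near $0$,
\[
 |\Rm_{g(t)}|\le\frac{C}{\rho^2+|t|}\quad\text{on }\mathcal U,\qquad \operatorname{diam}_{g(t)}\mathcal S\le C\sqrt{|t|}.
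\]
As $t\nearrow0$, the metrics $\Upsilon^*g(t)$ converge locally smoothly to a metric $g_0$ with
\[
 \rho^m|\nabla_{g_C}^m(g_0-g_C)|_{g_C}\le C_m\,\omega(-2\log\rho),\qquad m\ge0.
\]
\end{Corollary}

For closed flows, the exact rate also holds in the gauge of \eqref{eq:LYZ}.

\begin{Theorem}\label{thm:fixed}
In the setting of \eqref{eq:LYZ}, let $\omega$ be given by Theorem~\ref{thm:main}. For every $m\ge0$ and $\kappa>0$ there is $C$ such that, for all large $s$,
\[
 [\psi^*g^z(s)-\hg]_m+[\psi^*f^z(s)-\hf]_m\le Ce^{\kappa\hf}\omega(s)\quad\text{on }\{e^{\kappa\hf}\omega(s)\le1\}.
\]
In particular, \eqref{eq:LYZ} holds with $\gamma=\vartheta/(1-2\vartheta)$, with every $c>0$, and with $e^{\kappa\hf}$ in place of $e^{\hf/2}$.
\end{Theorem}

The shrinker itself is an example of case (iii). We do not decide whether a closed flow can be in case (iii), and we do not construct an example of case (i). Shrinkers with nonconical ends are outside the scope of the method.

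We now describe the proof. As in \cite{Sto,CL}, we compare the flow with the shrinker by harmonic map heat flow. We add a compactly supported vector field, which removes the unstable and slowly decaying diffeomorphism modes and prevents drift along the isometry group. In this gauge the nonlinear terms decay quadratically at infinity, so the Lyapunov--Schmidt reduction is elementary. The difficulty is that the gauge hides the gradient structure. We recover it by taking Hamilton's identity $f=\mathrm R+|\nabla f|^2+\mathrm{const}$, with the gauge vector field in place of $\nabla f$, as the definition of a potential. This replaces the global slice theorem and the analytic dependence of the entropy minimizer in \cite{LYZa,LYZb}. The proof of Theorem~\ref{thm:main} does not use \eqref{eq:LYZ}.

Section~\ref{sec:prelim} contains the linear estimates and the results we quote, and Section~\ref{sec:LS} carries out the reduction. We prove convergence in Section~\ref{sec:unique}, Theorem~\ref{thm:main} and Corollary~\ref{cor:cone} in Section~\ref{sec:rates}, and Theorem~\ref{thm:fixed} in Section~\ref{sec:fixed}.

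\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

Unmarked operators and pointwise norms refer to $\hg$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\nu)$, and $\|\cdot\|_1$ for the norm of $H^1(\nu)$. For a pair $(g,f)$ such that $\dd V_f=(4\pi)^{-n/2}e^{-f}\dd V_g$ has mass one, put
\[
 \mathcal W(g,f)=\int(\mathrm R_g+|\dd f|_g^2+f-n)\,\dd V_f,\qquad \Phi(g,f)=\tfrac12g-\Ric_g-\nabla^2_gf.
\]
The entropy $\bmu(g)$ is the infimum of $\mathcal W(g,\cdot)$ over compactly supported densities. Along variations that preserve the mass, Perelman's formula \cite{Per} reads
\begin{equation}\label{eq:var}
 \dot{\mathcal W}=\int\Big(\langle\Phi,\dot g\rangle_g+\big(\tfrac12\tr_g\dot g-\dot f\big)\big(2\Delta_gf-|\dd f|_g^2+\mathrm R_g+f\big)\Big)\dd V_f.
\end{equation}

We use the following standard facts; see \cite{LYZa,CM,CZ,LW}. Put $X=\nabla\hf$ and let $\Psi^s$ be its flow, so that $\hg(t)=e^{-s}(\Psi^s)^*\hg$, $t=-e^{-s}$, is a Ricci flow. On the end there are cone coordinates with $X=\frac r2\partial_r$, $\hf=r^2/4+O(1)$ and $|\nabla^m(\hg-g_C)|=O(r^{-2-m})$. We have $\mathrm R_{\hg}>0$ and $\bmu(\hg)<0$. Since $\hg$ splits off no line, its isometries preserve $\hf$ and form a compact group. We denote the space of Killing fields by $\mathfrak k$; they satisfy $\Div_{\hf}K=0$.

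The embedding $H^1(\nu)\subset L^2(\nu)$ is compact, and $\|ru\|\le C\|u\|_1$. The operator $L$ and the operator $P=\Delta_{\hf}+\frac12$ on vector fields are self-adjoint with discrete spectrum. Their eigensections grow at most polynomially, with all derivatives. Moreover,
\begin{equation}\label{eq:comm}
 L\Lie_W\hg=\Lie_{PW}\hg,\qquad \Div_{\hf}L=P\Div_{\hf},\qquad \Div_{\hf}\Lie_W\hg=PW+\nabla\Div_{\hf}W.
\end{equation}
The last identity gives $\mathfrak k\subset\ker P$ and $\frac12\|\Lie_W\hg\|^2=\|\nabla W\|^2+\|\Div_{\hf}W\|^2-\frac12\|W\|^2$. Let $\Pi_{\mathfrak k}$ be the orthogonal projection onto $\mathfrak k$, and write $(\dd W)_{ij}=\nabla_iW_j-\nabla_jW_i$. It follows that
\begin{gather}
 \|W\|_1\le C\big(\|\Lie_W\hg\|+\|\Pi_{\mathfrak k}W\|\big),\label{eq:korn}\\
 \tfrac12\|\dd W\|^2-\|W\|^2=\tfrac12\|\Lie_W\hg\|^2\qquad\text{if }\Div_{\hf}W=0.\label{eq:curl}
\end{gather}

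\subsection{Weighted H\"older estimates}

Fix $\alpha=1/4$ and a small $c_0>0$. For a tensor $u$ and the ball $\mathcal B=B(x,c_0r(x))$, put
\[
 |u|_m(x)=\sum_{j\le m}r(x)^j\sup_{\mathcal B}|\nabla^ju|+r(x)^{m+\alpha}[\nabla^mu]_{C^\alpha(\mathcal B)},\qquad \|u\|_{m,\beta}=\sup r^{-\beta}|u|_m.
\]
This norm defines the space $C^{m,\alpha}_\beta$. The next estimate is contained in \cite[Corollary~2.14]{LYZb}.

\begin{Proposition}\label{prop:elliptic}
If $u\in L^2(\nu)$ and $Lu\in C^{m,\alpha}_{-2}$, then $\|u\|_{m+2,0}\le C_m(\|Lu\|_{m,-2}+\|u\|)$.
\end{Proposition}

A \emph{rate} is a smooth nonincreasing function $\omega:\mathbb R\to(0,\infty)$ with $|\omega'|+|\omega''|\le C_0\omega$ for some $C_0$. We write $\bar\omega(x,s)=\omega(s-2\log r(x))$, so that $\bar\omega\ge\omega(s)$.

\begin{Lemma}\label{lem:linear}
Let $m\ge1$, and let $u$ be a bounded smooth tensor on $\hM\times[0,S]$ with
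\[
 \partial_su=B_2^{ij}\nabla_i\nabla_ju-\nabla_Xu+B_1*\nabla u+B_0*u+F,
\]
where $B_2\ge\frac12\hg^{-1}$ and $\|B_2\|_{m,0}+\|B_1\|_{m,-1}+\|B_0\|_{m,-2}\le C_0$. Suppose that a rate $\omega$ satisfies
\[
 \|u(s)\|\le\omega(s),\qquad \|u(0)\|_{m+2,0}\le\omega(0),\qquad r^2|F|_m\le\bar\omega.
\]
Then $|u|_{m+2}\le C\bar\omega$, where $C$ depends only on $m$, $C_0$ and $\hg$.
\end{Lemma}

\begin{proof}
Put $\mathcal P=\partial_s-B_2^{ij}\nabla_i\nabla_j+X$. Absorbing the gradient term gives
\[
 \mathcal P|u|^2\le Cr^{-2}(|u|^2+\bar\omega^2).
\]
On the end, $(\partial_s+X)\bar\omega=0$, and hence
\[
 \mathcal P\big((1-r^{-1})\bar\omega^2\big)\ge\big(\tfrac12r^{-1}-Cr^{-2}\big)\bar\omega^2.
\]
Thus, for a fixed large $A_1$, all large multiples of $(1-r^{-1})\bar\omega^2$ are supersolutions on $\{r\ge A_1\}$. On $\Omega_{A_1}$, the local maximum principle and the $L^2$ bound give $|u|\le C\omega(s)$. Since $u$ is bounded, comparison yields $|u|\le C\bar\omega$ everywhere.

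For the derivatives, pull back by $\Psi^s$ and rescale to the flow $\hg(t)$. This removes the drift $X$. At a point $(x,s)$, take the backward parabolic cylinder of radius $c\,e^{-s/2}r(x)$ in this flow, truncated at $t=-1$. After scaling it to unit size, the geometry and the coefficients are uniformly bounded, and $\bar\omega$ varies by a bounded factor. The claim follows from the Schauder estimates for equations that are H\"older continuous in space only \cite{Bra,Lor}.
\end{proof}

\subsection{Auxiliary results}

The first lemma shows that a divergence-free leading term cannot be removed by diffeomorphisms.

\begin{Lemma}\label{lem:essential}
Let $a\ne0$ be a smooth symmetric tensor with $\Div_{\hf}a=0$, such that $a$ and $\nabla a$ grow at most polynomially. Let $\epsilon_i\searrow0$, and let $G_i$ be metrics on domains exhausting $\hM$ with $(G_i-\hg)/\epsilon_i\to a$ in $C^2_{\rm loc}$. Then there are no embeddings $\Xi_i$ of exhausting domains, with $\Xi_i(\hp)$ bounded, such that $(\Xi_i^*G_i-\hg)/\epsilon_i\to0$ in $C^2_{\rm loc}$.
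\end{Lemma}

\begin{proof}
Such embeddings would subconverge to an isometry of $\hg$. Give the space of one-jets at $\hp$ of maps into $\hM$ an isometry-invariant metric. Let $d_i\to0$ be the distance from the jet of $\Xi_i$ to the compact orbit of jets of isometries. After composing with isometries, which changes $a$ only by an isometry, the nearest jet is that of the identity.

Comparing connections gives $\nabla\dd\Xi_i=O(\epsilon_i)$ in $C^1_{\rm loc}$. Integration along geodesics shows that $\Xi_i=\exp W_i$ with $W_i=O(d_i+\epsilon_i)$ in $C^3_{\rm loc}$. A subsequence of $W_i/(d_i+\epsilon_i)$ converges to a field $W$ with
\[
 \Lie_W\hg=-ca,\qquad c=\lim\epsilon_i/(d_i+\epsilon_i).
\]
If $c=0$, then $W$ is a Killing field whose one-jet at $\hp$ is nonzero and orthogonal to all Killing jets, which is impossible. So $c>0$. Since $\nabla^2W=\Rm*W+O(|\nabla a|)$, the fields $W$ and $\nabla W$ grow at most exponentially. Hence $c\|a\|^2=2\langle W,\Div_{\hf}a\rangle=0$, a contradiction.
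\end{proof}

The next lemma is the compactness argument of Zhang \cite{Zha}, also used in \cite[Section~3.2]{LYZb}.

\begin{Lemma}\label{lem:minimizer}
Let $(M_i',g_i')$ be closed $n$-manifolds with uniformly bounded geometry of every order. Let $f_i$ minimize $\mathcal W(g_i',\cdot)$, and let $p_i$ be a minimum point of $f_i$. Then a subsequence of $(M_i',g_i',f_i,p_i)$ converges smoothly to a limit $(M',g',f,p)$, and $\bmu(g')\le\lim\bmu(g_i')$.
\end{Lemma}

\begin{proof}
The functions $v_i=(4\pi)^{-n/4}e^{-f_i/2}$ have unit $L^2$ norm and solve
\[
 4\Delta v_i-\mathrm Rv_i+2v_i\log v_i+\big(\bmu(g_i')+n+\tfrac n2\log4\pi\big)v_i=0.
\]
The uniform Sobolev inequality bounds $\bmu(g_i')$ and the Dirichlet energies, and \cite[Lemma~2.1]{Zha} bounds $\sup v_i$. At $p_i$ the equation gives $v_i\ge c>0$. By elliptic estimates and the strong maximum principle, $v_i$ subconverges smoothly to a positive solution $v$ with $\int v^2\le1$. Testing its equation with cutoffs of $v$ gives $\bmu(g')\le\lim\bmu(g_i')+\log\int v^2$.
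\end{proof}

Finally, let $E$ be real analytic near $0\in\mathbb R^d$. The inequalities of \L ojasiewicz and Bochnak--\L ojasiewicz (see \cite{KMP}) state that, near $0$ and for some $\theta\in(0,\frac12)$,
\begin{equation}\label{eq:loj}
 |E(\xi)-E(0)|^{1-\theta}\le C|\nabla E(\xi)|,\qquad |E(\xi)-E(0)|\le C|\xi|\,|\nabla E(\xi)|.
\end{equation}
To find the exponent and the limit in case (i), we use the following extension of \cite{KMP} to perturbed gradient flows.

\begin{Theorem}[Choi--Hung {\cite[Section~7]{CH}}]\label{thm:CH}
Suppose $\nabla E(0)=0$ and $\nabla^2E(0)=0$. Let $\xi(s)$ be a smooth curve with $c/s\le|\xi(s)|\le Cs^{-c}$ for some $c>0$, such that
\[
 |\dot\xi-\nabla E(\xi)|\le C_k\big(|\xi|\,|\nabla E(\xi)|+|\xi|^k\big)\qquad\text{for every }k.
\]
Then $s^{1/(\ell-2)}\xi(s)$ has a nonzero limit for some rational $\ell\ge3$, which lies in a finite set determined by $E$.
\end{Theorem}

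\section{Lyapunov--Schmidt reduction}\label{sec:LS}

\subsection{The modulated DeTurck operator}

For $g=\hg+h$, let $V(g)^k=g^{ij}(\Gamma_{ij}^k-\hat\Gamma_{ij}^k)$. The standard formula for the Ricci--DeTurck operator and the shrinker equation give
\begin{equation}\label{eq:deturck}
\begin{gathered}
 g-2\Ric_g+\Lie_{V(g)-X}g=Lh+Q(h),\\
 Q(h)=(g^{ij}-\hg^{ij})\nabla_i\nabla_jh+\nabla h*\nabla h+\Rm*h*h,
\end{gathered}
\end{equation}
where the coefficients of the contractions are analytic in $h$. We also have
\begin{equation}\label{eq:oneform}
 g(V(g)-X,\cdot)=-\dd\hf+\Div_{\hf}h-\tfrac12\dd\tr h+h*\nabla h.
\end{equation}

Fix $\Lambda\ge1$; all constants may depend on it. Let $\mathcal V\supset\mathfrak k$ be the span of the eigenfields of $P$ with eigenvalue at least $-\Lambda$, and put $\mathcal G=\{\Lie_W\hg:W\in\mathcal V\}$. By \eqref{eq:comm}, $L$ preserves $\mathcal G$ and $\mathcal G^\perp$. If $a\in\mathcal G^\perp$ is an eigentensor with eigenvalue at least $-\Lambda$, then $\Div_{\hf}a$ lies in $\mathcal V\cap\mathcal V^\perp$. Thus
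\begin{equation}\label{eq:divfree}
 \text{eigentensors in $\mathcal G^\perp$ with eigenvalue at least $-\Lambda$ are divergence free.}
\end{equation}
In particular, $\ker L\cap\mathcal G^\perp=\ISD$. Let $\Pi_+,\Pi_0,\Pi_-$ be the projections onto the positive, zero and negative spectral subspaces of $L$ in $\mathcal G^\perp$.

Choose a compactly supported cutoff $\chi$ with $\langle\chi W,W\rangle\ge\frac12\|W\|^2$ on $\mathcal V$, and put $\mathcal Y=\chi\mathcal V$. The map
\begin{equation}\label{eq:iso}
 \mathcal Y\to\mathcal G\oplus\mathfrak k,\qquad Y\mapsto(\Pi_{\mathcal G}\Lie_Y\hg,\ \Pi_{\mathfrak k}Y)
\end{equation}
is an isomorphism. Indeed, the dimensions agree. The symmetric operator $W\mapsto\Div_{\hf}\Lie_W\hg$ preserves $\mathcal V$ and has kernel $\mathfrak k$. So an element of the kernel of \eqref{eq:iso} is orthogonal to $\mathcal V$, and therefore vanishes.

Consequently, if $\|h\|_{2,0}\le\delta$ with $\delta$ small and $\mathcal F\in L^2(\nu)$, there is a unique $Y=Y(h,\mathcal F)\in\mathcal Y$ with
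\begin{equation}\label{eq:Y}
 Q(h)+\Lie_Yg+\mathcal F\perp\mathcal G,\qquad \int g(V(g)-X+Y,K)\,\dd\nu=0\quad\text{for all }K\in\mathfrak k.
\end{equation}
The second condition is modeled on gradient fields, which satisfy $\int g(\nabla^gf,K)\,\dd\nu=0$ for every $g$ and $f$. Put
\[
 Y(h)=Y(h,0),\qquad N(h)=Q(h)+\Lie_{Y(h)}g\in\mathcal G^\perp.
\]
Note that $|Y(h,\mathcal F)-Y(h)|\le C\|\mathcal F\|$.

\begin{Lemma}\label{lem:N}
We have $Y(0)=0$. If $\|h\|_{2,0},\|h'\|_{2,0}\le\delta$, $w=h-h'$ and $\beta\ge0$, then
\begin{gather}
 |Y(h)-Y(h')|+\|(\Pi_0+\Pi_+)(N(h)-N(h'))\|\le C_\beta(\|h\|_{2,\beta}+\|h'\|_{2,\beta})\|w\|,\label{eq:N1}\\
 |\langle N(h)-N(h'),v\rangle|\le C\delta\|w\|_1\|v\|_1,\qquad \|N(h)\|\le C_\beta\|h\|_{2,\beta}^2.\label{eq:N2}
\end{gather}
\end{Lemma}

\begin{proof}
The first three terms in \eqref{eq:oneform} are orthogonal to $\mathfrak k$. So \eqref{eq:Y} is a uniformly invertible linear system for $Y(h)$, whose right side consists of pairings of $Q(h)$ and $h*\nabla h$ with eigensections. Its matrix is Lipschitz in $h\in L^2(\nu)$. Write
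\[
 Q(h)-Q(h')=\sum_{l=0}^2A_l*\nabla^lw,\qquad |\nabla^jA_l|\le C(|h|_2+|h'|_2)\quad(j\le l),
\]
and similarly for $h*\nabla h$. In a pairing with an eigensection, move all derivatives off $w$. Polynomial factors are square integrable, so this gives \eqref{eq:N1}. For the first bound in \eqref{eq:N2}, integrate the term $l=2$ by parts once and use $\|rv\|\le C\|v\|_1$. The second follows from $|Q(h)|\le C|h|_2^2$ and \eqref{eq:N1}.
\end{proof}

\subsection{The center family and its entropy}

Compactly supported smooth tensors project onto the finite-dimensional space $\ISD\oplus\mathcal G$. We can therefore fix a linear map $\zeta:\ISD\to C_c^\infty\cap\mathcal G^\perp$ with $\Pi_0\zeta(b)=b$. In this subsection $m\ge6$ is arbitrary, and $\xi$ ranges over a neighborhood of $0\in\ISD$ that may depend on $m$.

\begin{Proposition}\label{prop:center}
There are real analytic maps $\xi\mapsto k(\xi)\in C^{m+2,\alpha}_0\cap\mathcal G^\perp$ and $\xi\mapsto b(\xi)\in\ISD$ with
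\[
 Lk+N(k)=\zeta(b),\qquad \Pi_0k=\xi,\qquad k=\xi+O(|\xi|^2),\qquad b=O(|\xi|^2).
\]
Their germs do not depend on $m$. Every solution $h\in\mathcal G^\perp$ of $Lh+N(h)=0$ with $\|h\|_{m+2,0}$ small equals $k(\xi)$ for some $\xi$ with $b(\xi)=0$.
\end{Proposition}

\begin{proof}
Give $\mathcal X=\{k\in C^{m+2,\alpha}_0\cap\mathcal G^\perp:Lk\in C^{m,\alpha}_{-2}\}$ the graph norm. By \eqref{eq:deturck}, and since $\mathcal Y$ consists of compactly supported fields, $N:\mathcal X\to C^{m,\alpha}_{-2}\cap\mathcal G^\perp$ is analytic near $0$ and vanishes to second order. By the Fredholm alternative and Proposition~\ref{prop:elliptic}, the map $(k,b)\mapsto(Lk-\zeta(b),\Pi_0k)$ is an isomorphism from $\mathcal X\times\ISD$ onto $(C^{m,\alpha}_{-2}\cap\mathcal G^\perp)\times\ISD$. The analytic implicit function theorem gives all the assertions.
\end{proof}

Put $g_\xi=\hg+k(\xi)$ and $W_\xi=X-V(g_\xi)-Y(k(\xi))$. Then
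\begin{equation}\label{eq:almost}
 g_\xi-2\Ric_{g_\xi}-\Lie_{W_\xi}g_\xi=\zeta(b(\xi)).
\end{equation}
Define
\[
 f_\xi=\mathrm R_{g_\xi}+|W_\xi|_{g_\xi}^2+c(\xi),\qquad E(\xi)=2\mathcal W(g_\xi,f_\xi),\qquad U_\xi=g_\xi(W_\xi,\cdot)-\dd f_\xi,
\]
where the constant $c(\xi)$ normalizes the mass. The first two terms of $f_\xi$ depend analytically on $\xi$ in $C^{m,\alpha}_2$. For small complex $\xi$, their sum has real part at least $r^2/8-C$. Hence $c(\xi)$, $f_\xi$ and $E$ are analytic. Hamilton's identity gives $f_0=\hf$.

\begin{Proposition}\label{prop:gradient}
We have $\|U_\xi\|_{m-2,3}\le C|b(\xi)|$ and $|\nabla E(\xi)-b(\xi)|\le C|\xi|\,|b(\xi)|$.
\end{Proposition}

\begin{proof}
We omit the subscript $\xi$ and write $\zeta=\zeta(b)$ and $\sigma=\dd U$. Note that $\sigma\in C^{m,\alpha}_0$.

\emph{Step 1.} In this step all operators refer to $g=g_\xi$. By \eqref{eq:almost},
\[
 \nabla_iW_j=\tfrac12\sigma_{ij}+\tfrac12g_{ij}-\Ric_{ij}-\tfrac12\zeta_{ij}.
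\]
Insert this in $\Ric_{ij}W^j=\nabla^j\nabla_iW_j-\nabla_i\Div W$ and in $\nabla_i|W|^2=2W^j\nabla_iW_j$. This gives
\begin{align*}
 2\Ric_{ij}W^j&=\nabla^j\sigma_{ij}+\nabla_i\mathrm R-(\Div\zeta)_i+\nabla_i\tr\zeta,\\
 \nabla_i|W|^2&=\sigma_{ij}W^j+W_i-2\Ric_{ij}W^j-\zeta_{ij}W^j.
\end{align*}
Eliminating the Ricci term, we obtain
\begin{equation}\label{eq:U}
 U_i=(\nabla^j-W^j)\sigma_{ij}+J_i,\qquad J=\zeta(W,\cdot)-\Div\zeta+\dd\tr\zeta.
\end{equation}
The form $J$ has fixed compact support and is $O(|b|)$ with its derivatives. Since $\sigma$ is closed, exterior differentiation gives
\begin{equation}\label{eq:sigma}
 \Delta_g\sigma-\Lie_W\sigma+\sigma+\Rm_g*\sigma=\dd J.
\end{equation}

\emph{Step 2.} Decompose $U=T+\dd\phi$ in $H^1(\nu)$ with $\Div_{\hf}T=0$. The second condition in \eqref{eq:Y} gives $T\perp\mathfrak k$. The operator in \eqref{eq:U} differs from its value at $\xi=0$ by $O(|\xi|)*\nabla\sigma+O(|\xi|r)*\sigma$. Pairing \eqref{eq:U} with $T$, integrating by parts and using $\sigma=\dd T$, we find
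\[
 \Big|\|T\|^2-\tfrac12\|\dd T\|^2\Big|\le C|\xi|\,\|T\|_1^2+C|b|\,\|T\|.
\]
By \eqref{eq:curl} and \eqref{eq:korn}, the left side is at least $c\|T\|_1^2$. Thus $\|\sigma\|\le C|b|$.

Since $W-X\in C^{m+1,\alpha}_{-1}$ and $\nabla X=\frac12\hg-\Ric_{\hg}$, the term $\sigma$ in \eqref{eq:sigma} cancels the leading zeroth-order part of $\Lie_W\sigma$. So $\sigma$ is a stationary solution of an equation of the form in Lemma~\ref{lem:linear}. If $b\ne0$, apply that lemma with $\omega(s)=C|b|e^{S-s}$, taking $S$ so large that the initial bound holds. At $s=S$ it gives $\|\sigma\|_{m,2}\le C|b|$. If $b=0$, then $\sigma=0$. The estimate for $U$ now follows from \eqref{eq:U}.

\emph{Step 3.} Let a dot denote the derivative in a unit direction $a\in\ISD$. At $\xi=0$ we have $\dot g=a$, and $\dot U=0$ because $b=O(|\xi|^2)$. Then \eqref{eq:oneform} gives $\dd\dot f=\frac12\dd\tr a$, and the normalization gives $\dot f=\frac12\tr a$. By analyticity, for small $\xi$,
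\[
 |\Div^g_f\dot g|+\big|\tfrac12\tr_g\dot g-\dot f\big|\le C|\xi|r^2.
\]
Equation \eqref{eq:almost}, its trace and the definition of $f$ give
\begin{gather*}
 2\Phi(g,f)=\zeta+\Lie_Ug,\\
 2\Delta_gf-|\dd f|_g^2+\mathrm R_g+f=n+c(\xi)-\tr_g\zeta-2\Div_gU+U(W+\nabla^gf).
\end{gather*}
Insert these in \eqref{eq:var} and integrate $\Lie_Ug$ by parts. The constant $n+c(\xi)$ does not contribute, because the mass is fixed. By Step 2,
\[
 \dot E=\int\langle\zeta,\dot g\rangle_g\,\dd V_f+O(|\xi||b|)=\langle b,a\rangle+O(|\xi||b|).\qedhere
\]
\end{proof}

\section{Uniqueness of local tangent flows}\label{sec:unique}

\subsection{Basic setups}

Conditions (T1) and (T2), together with Shi's local estimates with initial derivative bounds \cite[Theorem~14.16]{CCG}, give, for each $B>2A$ and each $m$,
\begin{equation}\label{eq:annulus}
 |g_i(t)-\hg(t)|_m\le C_mr^{-2}+o(1)\quad\text{on }\{2A\le r\le B\}\times[-1,0)\quad\text{as }i\to\infty.
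\end{equation}
In particular, for large $i$ the annulus $\iota_i(\{2A\le r\le3A\})$ has width at least $c\sqrt{\tau_i}$ at all times $t\ge-\tau_i$. Hence (T3) implies
\begin{equation}\label{eq:nested}
 \iota_j(\Omega_B)\subset\iota_i(\Omega_{3A})\qquad\text{for fixed $B$, fixed large $i$, and all large $j$.}
\end{equation}

\begin{Lemma}\label{lem:examples}
The flow has the local tangent flow $\hg$ in each of the following cases.
\begin{itemize}
\item[\rm(a)] $M$ is closed and $\hg$ generates a tangent flow at a time-zero point $z$.
\item[\rm(b)] $g(t)$ is complete with bounded curvature on compact time intervals, and for some $p\in M$ and $\tau_i\searrow0$, the manifolds $(M,\tau_i^{-1}g(-\tau_i),p)$ converge smoothly to $(\hM,\hg)$ with some base point.
\end{itemize}
\end{Lemma}

\begin{proof}
Condition (T1) is given. Condition (T2) follows from pseudolocality \cite[Theorem~10.3]{Per}, \cite{Lu}, applied to balls of radius $cr$. By the width estimate above, (T3) holds for a larger $A$ and large $i$ once $\iota_j(\Omega_B)$ meets $\iota_i(\Omega_{2B})$ for a fixed $B$ and all large $i\le j$. In case (b), both sets contain $p$.

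In case (a), let $\nu_t$ be the conjugate heat kernel measure based at $z$. Its rescalings converge to $\nu$, so $\nu_{-\tau_i}(\iota_i(\Omega_B))>3/4$ for a large $B$ and all large $i$. Let $\eta$ be a radial cutoff equal to $1$ on $\iota_i(\Omega_B)$ and supported in $\iota_i(\Omega_{2B})$. By \eqref{eq:annulus},
\[
 \Big|\frac{\dd}{\dd t}\int\eta\,\dd\nu_t\Big|\le\sup|\Delta_{g(t)}\eta|\le CB^{-2}\tau_i^{-1}.
\]
For $B$ large this gives
\begin{equation}\label{eq:mass}
 \nu_t(\iota_i(\Omega_{2B}))\ge\tfrac12\qquad(-\tau_i\le t<0).
\end{equation}
Taking $t=-\tau_j$ shows that the two sets meet.
\end{proof}

From now on we assume (T1)--(T3). Choose $R_i\to\infty$ sufficiently slowly, and radial cutoffs $\chi_i$ at scale $R_i$, equal to $1$ on $\Omega_{R_i}$ and to $0$ outside $\Omega_{2R_i}$. On $\hM\times[-1,0)$ put
\[
 \tilde g_i(t)=\chi_ig_i(t)+(1-\chi_i)\hg(t),\qquad \mathcal R_i=\partial_t\tilde g_i+2\Ric_{\tilde g_i}.
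\]
The error $\mathcal R_i$ is supported in $\{R_i\le r\le2R_i\}$. By (T1) and \eqref{eq:annulus}, for every $m$,
\begin{equation}\label{eq:data}
 \|\tilde g_i(-1)-\hg\|_{m,0}+\sup_t\|\mathcal R_i(t)\|_{m,-2}\to0.
\end{equation}

We construct diffeomorphisms $\phi_s$ of $\hM$, $s\ge0$, and usually suppress the index $i$. Write
\[
 G(s)=\hg+h(s)=e^s\phi_s^*\tilde g_i(-e^{-s}),\qquad \mathcal F(s)=\phi_s^*\mathcal R_i(-e^{-s}).
\]
By \eqref{eq:iso} and the inverse function theorem, we can take $\phi_0$ to be the time-one flow of a small element of $\mathcal Y$, so that $h(0)\perp\mathcal G$ and $\|h(0)\|_{m,0}\to0$ as $i\to\infty$. We then require
\[
 \partial_s\phi_s=\dd\phi_s(Z),\qquad Z=V(G)-X+Y(h,\mathcal F).
\]
Thus $\partial_sG=G-2\Ric_G+\Lie_ZG+\mathcal F$. By \eqref{eq:deturck} and \eqref{eq:Y},
\begin{equation}\label{eq:flow}
 \partial_sh=Lh+N(h)+F,\qquad h\perp\mathcal G,\qquad F=\mathcal F+\Lie_{Y(h,\mathcal F)-Y(h)}G.
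\end{equation}

For the maps $(\phi_s\circ\Psi^s)^{-1}:(\hM,\tilde g_i(t))\to(\hM,\hg(t))$, this is harmonic map heat flow with an additional term of finite rank. After one integration by parts and a change of variables in \eqref{eq:Y}, the coefficients of this term are locally Lipschitz functions of the map in $C^2$. Both metrics have bounded geometry on compact time intervals. The usual contraction argument therefore gives a smooth solution for a short time, which continues as long as $\|h\|_{2,0}<\delta$ and the derivatives of $h$ stay bounded. Outside a compact set, $h$ solves a homogeneous linear parabolic system with zero initial data. So on finite time intervals it decays faster than every power of $r$, with all derivatives, and its weighted norms are continuous in $s$.

\begin{Proposition}\label{prop:apriori}
There are positive numbers $\epsilon_i$ and $\epsilon_{i,m}$, tending to $0$ as $i\to\infty$, with the following property. Suppose $\|h\|_{2,0}\le\delta$ on $[0,S]$. Then $\|F(s)\|\le\epsilon_i\exp(-e^s)$. If $\omega$ is a rate and $\|h\|\le\omega$ on $[0,S]$, then
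\begin{equation}\label{eq:apriori}
 |h|_m\le C_m\big(1+\epsilon_{i,m}/\omega(0)\big)\,\bar\omega\qquad\text{on }\hM\times[0,S].
\end{equation}
The constants $C_m$ are independent of $i$ and $S$, and depend on $\omega$ only through $C_0$.
\end{Proposition}

\begin{proof}
For fixed $x$, the point $\phi_s^{-1}(x)$ moves with velocity $-Z=X+O(r^{-1})$. Its radius $r_s$ therefore satisfies
\begin{equation}\label{eq:radius}
 \Big|\frac{\dd}{\dd s}\big(e^{-s}r_s^2\big)\Big|\le Ce^{-s}.
\end{equation}
So $\mathcal F$ is supported where $R_i/2\le e^{-s/2}r\le4R_i$, and there $\bar\omega\ge\omega(0)$. By \eqref{eq:data} and scaling, $r^{2+m}|\nabla_G^m\mathcal F|_G\to0$ uniformly as $i\to\infty$. The Gaussian weight then gives the bound on $\|F\|$.

Equation \eqref{eq:flow} has the form in Lemma~\ref{lem:linear}, with $B_2=G^{-1}$ and source $\Lie_{Y(h,\mathcal F)}G+\mathcal F$. By Lemma~\ref{lem:N}, $|Y(h,\mathcal F)|\le C(\|h\|+\|\mathcal F\|)$. A bound on $\|h\|_{m+1,0}$ controls the coefficients and the source at order $m$. Induction with a constant rate therefore bounds every $\|h\|_{m,0}$. One more application of the lemma gives \eqref{eq:apriori}.
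\end{proof}

Let $\delta_1\ll\delta$, and let $S_i\in(0,\infty]$ be the maximal time up to which the solution exists with $\|h\|_{2,0}\le\delta$ and $\|h\|\le\delta_1$. By \eqref{eq:apriori} with $\omega\equiv\delta_1$,
\begin{equation}\label{eq:small}
 \|h(s)\|_{m,0}\le C_m(\delta_1+\epsilon_{i,m})\qquad(0\le s<S_i).
\end{equation}
Hence, for large $i$, either $S_i=\infty$ or $\|h(S_i)\|=\delta_1$.

\subsection{Finite length}

On $[0,S_i)$ put $\xi=\Pi_0h$, $b=b(\xi)$, $w=h-k(\xi)$ and $w_\pm=\Pi_\pm w$, so that $w=w_++w_-$. Then $b=\Pi_0N(k)$, and
\begin{equation}\label{eq:w}
 \partial_sw=Lw+N(h)-N(k)+\zeta(b)-\mathrm Dk[\dot\xi]+F.
\end{equation}
The spectral gap gives $\pm\langle Lw_\pm,w_\pm\rangle\ge c_1\|w_\pm\|_1^2$. For small $\delta$, Lemma~\ref{lem:N} therefore yields
\begin{gather}
 |\dot\xi-b|\le C\|h\|_{2,1}\|w\|+\|F\|,\label{eq:xi}\\
 \pm\frac{\dd}{\dd s}\|w_\pm\|^2\ge c_1\|w_\pm\|^2-\frac{c_1}8\|w_\mp\|^2-C|b|^2-C\|F\|^2.\label{eq:wpm}
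\end{gather}
For a small constant $c_2>0$, define
\[
 H=E(\xi)-E(0)+c_2\big(\|w_+\|^2-\|w_-\|^2\big)-c_2^{-1}\epsilon_i^2e^{-2s}.
\]

\begin{Lemma}\label{lem:length}
For $0\le s_1<s_2<S_i$,
\begin{equation}\label{eq:length}
 \int_{s_1}^{s_2}\big(|\dot\xi|+\|w\|\big)\,\dd s\le C\big(|H(s_1)|^\theta+|H(s_2)|^\theta\big).
\end{equation}
If $S_i=\infty$, then $w\to0$, and $\xi$ has a limit $\xi_i^\infty$ with $|\xi-\xi_i^\infty|\le Cs^{-\theta/(1-2\theta)}$.
\end{Lemma}

\begin{proof}
Put $D=|b|+\|w\|+\epsilon_ie^{-s}$. By Proposition~\ref{prop:gradient} and \eqref{eq:xi},
\[
 \frac{\dd}{\dd s}E(\xi)\ge\tfrac12|b|^2-C\delta^2\|w\|^2-C\|F\|^2.
\]
Choose first $c_2$ and then $\delta$ small. Then \eqref{eq:wpm} gives $H'\ge cD^2$, while \eqref{eq:loj} gives $|H|^{1-\theta}\le CD$. Hence $(\operatorname{sgn}(H)|H|^\theta)'\ge cD$ away from the at most one zero of $H$. Since $|\dot\xi|\le CD$, this proves \eqref{eq:length}.

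If $S_i=\infty$, then $D$ is integrable because $H$ is bounded. So $\xi$ converges and $H\nearrow0$. Also $w\to0$, since $\|w\|$ is Lipschitz in $s$ by \eqref{eq:small}. The inequality $H'\ge c|H|^{2-2\theta}$ gives $|H|\le Cs^{-1/(1-2\theta)}$, and the last assertion follows from \eqref{eq:length}.
\end{proof}

\subsection{Convergence to the shrinker}

\begin{Proposition}\label{prop:converge}
For all large $i$, we have $S_i=\infty$, and $h(s)\to0$ in $L^2(\nu)$ and in $C^\infty_{\rm loc}$ as $s\to\infty$.
\end{Proposition}

\begin{proof}
\emph{Step 1.} We first show that the entropy is almost constant. Close up $\Omega_{4R_i}$ by attaching a second copy of it as a cap. On the resulting closed manifold $M_i'$, let $g_i'(t)$ equal $\tilde g_i(t)$ on $\Omega_{3R_i}$ and interpolate from $\hg(t)$ to $g_C$ on $\{3R_i\le r\le4R_i\}$. On the cap, let it be $R_i^2$ times a fixed metric. Then $|\partial_tg_i'+2\Ric_{g_i'}|\le CR_i^{-2}$.

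The function $\mu_i(s)=\bmu(e^sg_i'(-e^{-s}))$ is locally Lipschitz on $[0,\infty)$. At a time of differentiability, let $f$ be a minimizer and $\Phi$ its defect. Since $\Div_f\Phi=0$, \eqref{eq:var} and Young's inequality give
\begin{equation}\label{eq:monotone}
 \mu_i'(s)+CR_i^{-4}e^{-2s}\ge\int|\Phi|^2\,\dd V_f.
\end{equation}
By (T1) and \eqref{eq:nested}, the slices at $s_{ij}=\log(\tau_i/\tau_j)$ contain almost isometric copies of arbitrarily large pieces of $\hg$ as $j\to\infty$. Thus $\limsup_j\mu_i(s_{ij})\le\bmu(\hg)$, and \eqref{eq:monotone} gives
\[
 \mu_i\le\bmu(\hg)+CR_i^{-4}\qquad\text{on }[0,\infty).
\]

For $s_i\in[0,S_i)$, the slices have uniformly bounded geometry by \eqref{eq:small}. The limit in Lemma~\ref{lem:minimizer} has negative entropy, so it is not $\mathbb R^n$. Hence the minimum points of the minimizers stay in $\phi_{s_i}(\Omega_B)$ for a fixed $B$, and the minimizers subconverge smoothly in the charts $\phi_{s_i}$. For $s_i=0$ the limit metric is $\hg$, so $\liminf\mu_i(0)\ge\bmu(\hg)$. It follows that the integral over $[0,\infty)$ of the left side of \eqref{eq:monotone} tends to $0$.

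\emph{Step 2.} Suppose $S_i<\infty$ along a subsequence. By \eqref{eq:N2}, $\frac{\dd}{\dd s}\|h\|^2\le C\|h\|^2+C\epsilon_i^2$, so $S_i\to\infty$. By \eqref{eq:small}, $h_i(S_i+\cdot)$ subconverges to a solution of
\[
 \partial_sh=Lh+N(h)\quad\text{on }(-\infty,0],\qquad h\perp\mathcal G,\qquad\|h\|_{m,0}\le C_m\delta_1,\qquad\|h(0)\|=\delta_1.
\]
Given $s\le0$, Step 1 provides times $s_i<S_i$ with $s_i-S_i\to s$ at which the left side of \eqref{eq:monotone} tends to $0$. The limit of the minimizers is a function $f$ with $\Phi(G(s),f)=0$, where $G=\hg+h$ now denotes the limit. The Hessian of $f$ is bounded.

\emph{Step 3.} We show that this limit is stationary. At each time, $\dot h=\Lie_UG$, where $U=Z+\nabla^Gf\in H^1(\nu)$. By \eqref{eq:Y}, $\int G(U,K)\,\dd\nu=0$ for $K\in\mathfrak k$, so $\|\Pi_{\mathfrak k}U\|\le C\delta\|U\|$. Since $\|\Lie_Uh\|\le C\delta\|U\|_1$, \eqref{eq:korn} gives $\|U\|_1\le C\|\dot h\|$. By \eqref{eq:divfree}, $\Pi_0+\Pi_+$ annihilates $\Lie_U\hg$. Therefore
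\[
 \|(\Pi_0+\Pi_+)\dot h\|\le\|\Lie_Uh\|\le C\delta\|\dot h\|.
\]
Differentiating the equation and using \eqref{eq:N2}, we get
\[
 \frac12\frac{\dd}{\dd s}\|\dot h\|^2\le\langle L\dot h,\dot h\rangle+C\delta\|\dot h\|_1^2\le-c\|\dot h\|^2.
\]
As $\|\dot h\|$ is bounded on $(-\infty,0]$, it vanishes.

By Proposition~\ref{prop:center}, $h=k(\xi_*)$ with $b(\xi_*)=0$. Proposition~\ref{prop:gradient} and \eqref{eq:loj} give $E(\xi_*)=E(0)$. Hence $H_i(S_i)\to0$. Since $H_i(0)\to0$ and $\xi_i(0)\to0$, \eqref{eq:length} forces $\xi_*=0$. This contradicts $\|h(0)\|=\delta_1$, so $S_i=\infty$ for large $i$.

\emph{Step 4.} By Lemma~\ref{lem:length} and \eqref{eq:small}, $G_i(s)\to g_{\xi_i^\infty}$ locally smoothly as $s\to\infty$. Since $\delta_1$ can be taken arbitrarily small, $\xi_i^\infty\to0$ as $i\to\infty$. Consider the almost isometric embeddings $\phi_{s_{ij}}^{-1}\circ\iota_i^{-1}\circ\iota_j$. They keep $\hp$ in a compact set, because $\mathrm R_{\hg}(\hp)>0$ and $|\Rm_G|\le Cr^{-2}$. As $j\to\infty$ they subconverge to an isometry $\Xi_i:(\hM,\hg)\to(\hM,g_{\xi_i^\infty})$, and $\Xi_i(\hp)$ is bounded in $i$.

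If $\xi_i^\infty\ne0$ for infinitely many $i$, then $k(\xi_i^\infty)/|\xi_i^\infty|$ subconverges to a unit element of $\ISD$. This contradicts Lemma~\ref{lem:essential}. So $\xi_i^\infty=0$ for large $i$.
\end{proof}

\section{Sharp rates of convergence}\label{sec:rates}

Fix $i$ as in Proposition~\ref{prop:converge}. Constants may now depend on the flow.

\subsection{The leading term}

\begin{Proposition}\label{prop:rates}
One of the following holds, with limits taken in $L^2(\nu)$.
\begin{itemize}
\item[\rm(a)] $s^{1/(\ell-2)}h(s)\to a\in\ISD\setminus\{0\}$, with $\ell$ as in Theorem~\ref{thm:CH}.
\item[\rm(b)] $e^{\lambda s}h(s)\to a\ne0$, where $0<\lambda\le\Lambda$, $La=-\lambda a$ and $\Div_{\hf}a=0$.
\item[\rm(c)] $\|h(s)\|\le Ce^{-\Lambda s}$.
\end{itemize}
\end{Proposition}

\begin{proof}
\emph{Step 1.} Choose $\lambda_0\in(0,\frac12]$ such that every nonzero eigenvalue of $L$ has modulus at least $4\lambda_0$. Put
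\[
 \mathfrak m(s)=\sup_{s'\ge0}e^{-\lambda_0|s-s'|}\|h(s')\|+e^{-\lambda_0s}.
\]
Then $\mathfrak m\to0$, and $\log\mathfrak m$ is $\lambda_0$-Lipschitz. Apply \eqref{eq:apriori} on $[0,s]$ with the rate $s'\mapsto\mathfrak m(s)e^{\lambda_0(s-s')}$. It gives $\|h\|_{2,1}\le C\mathfrak m$, so $\|N(h)+F\|\le C\mathfrak m^2$ by \eqref{eq:N2}. Duhamel's formula, forward for $\Pi_-h$ and backward from infinity for $\Pi_+h$, yields
\begin{equation}\label{eq:quadratic}
 \|h-\xi\|+|\dot\xi|\le C\mathfrak m^2.
\end{equation}
If $\mathfrak m\le\eta$ on $[s_1,\infty)$, it follows that
\[
 \|h(s')\|\le|\xi(s)|+C\eta\,\mathfrak m(s)e^{\lambda_0|s-s'|}\qquad(s,s'\ge s_1).
\]
For small $\eta$ we obtain $\mathfrak m\le2|\xi|+Ce^{-\lambda_0s}$, and hence $|\dot\xi|\le C(|\xi|^2+e^{-2\lambda_0s})$. Thus the inequality $|\xi|>e^{-\lambda_0s}$ persists once it holds at a sufficiently late time, and then $|\dot\xi|\le C|\xi|^2$. So either $\|h\|\le Ce^{-\lambda_0s}$, or for large $s$
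\begin{equation}\label{eq:slow}
 |\xi|\ge c/s,\qquad \|h\|_{2,1}\le C\mathfrak m\le C|\xi|.
\end{equation}

\emph{Step 2.} Suppose $\|h\|\le Ce^{-\lambda s}$ for some $\lambda>0$. Then \eqref{eq:apriori} gives $\|h\|_{2,2\lambda}\le Ce^{-\lambda s}$, so $\|N(h)+F\|\le Ce^{-2\lambda s}$. By Duhamel's formula, for every $\lambda'<2\lambda$,
\[
 h(s)=\sum_{0<\lambda_j<2\lambda}e^{-\lambda_js}a_j+O(e^{-\lambda's}),\qquad a_j\in\mathcal G^\perp,\quad La_j=-\lambda_ja_j.
\]
If some $a_j$ is nonzero, the first such term gives (b), by \eqref{eq:divfree}, or (c). Otherwise we repeat the argument with $3\lambda/2$ in place of $\lambda$. After finitely many steps we reach (b) or (c).

\emph{Step 3.} Suppose \eqref{eq:slow} holds. We compare $w$ with $b$ by the cone argument of Merle--Zaag \cite{MZ}. For a small $\eta_0\in(0,\frac18]$, put
\[
 x=|b|^2+e^{-2\eta_0s},\qquad y_\pm=\|w_\pm\|^2.
\]
Since $|\dot b|\le C|\xi||\dot\xi|$, \eqref{eq:xi} gives $|x'|\le3\eta_0(x+y_++y_-)$ for large $s$. Choose $C_1$ large in terms of the constants in \eqref{eq:wpm}, and then $\eta_0$ with $3C_1\eta_0\le c_1/8$. By \eqref{eq:wpm},
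\[
 (y_+-y_--C_1x)'\ge\tfrac34c_1(y_+-y_--C_1x).
\]
This function is bounded, so $y_+\le y_-+C_1x$. Using this in \eqref{eq:wpm}, we get
\[
 (y_--C_1x)'\le-\tfrac12c_1(y_--C_1x).
\]
Hence $y_++y_-\le Cx$. With $\mathfrak d=\sqrt x$, Proposition~\ref{prop:gradient}, \eqref{eq:xi} and \eqref{eq:slow} give, for large $s$,
\begin{equation}\label{eq:slaved}
 \|w\|+|\dot\xi|\le C\mathfrak d,\qquad |\mathfrak d'|\le\tfrac14\mathfrak d,\qquad |\dot\xi-\nabla E(\xi)|\le C|\xi|\,|\nabla E(\xi)|+Ce^{-\eta_0s}.
\end{equation}
By \eqref{eq:slow} and Lemma~\ref{lem:length}, $c/s\le|\xi|\le Cs^{-\theta/(1-2\theta)}$. In particular, $e^{-\eta_0s}\le C_k|\xi|^k$ for every $k$. Also $\nabla E=O(|\xi|^2)$. Theorem~\ref{thm:CH} and \eqref{eq:quadratic} now give (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $s_0=-\log\tau_i$ and $\Theta_s=\iota_i\circ\phi_{s-s_0}$. By \eqref{eq:radius}, $\phi_{s-s_0}$ maps $\Omega_{e^{(s-s_0)/2}}$ into $\Omega_{R_i}$, where $\tilde g_i=g_i$. So the tensor in the theorem is a restriction of $h(s-s_0)$. The assertion about $\iota_j(\hp)$ was proved in Step 4 of Proposition~\ref{prop:converge}.

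If (a) or (b) of Proposition~\ref{prop:rates} holds for some $\Lambda$, we are in case (i) or (ii). Otherwise (c) holds for every $\Lambda$, and we are in case (iii). In each case $\omega$ extends from $[1,\infty)$ to a rate, and \eqref{eq:apriori} gives \eqref{eq:main}. This estimate also upgrades the convergence of $h/\omega$ from $L^2(\nu)$ to $C^\infty_{\rm loc}$.

Suppose that embeddings $\Theta_j'$ violate the optimality statement. Since $\mathrm R_{\hg}(\hp)>0$ and $|\Rm_G|\le Cr^{-2}$, the maps $\Theta_{s_j}^{-1}\circ\Theta_j'$ keep $\hp$ in a compact set. They are therefore defined on exhausting domains, and they contradict Lemma~\ref{lem:essential}.

Applied at the times $s_j=-\log\tau_j$, optimality shows that the three cases exclude one another, and that $\ell$ and $\lambda$ do not depend on the gauge. In particular, case (i) is already detected with $\Lambda=1$, so the finite set of exponents depends only on $\hg$.
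\end{proof}

\subsection{The time-zero slice}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
Rescale so that $\tau_i=1$, and identify $\Omega_{R_i}$ with its image in $M$. By \eqref{eq:radius}, $\rho=\lim_{s\to\infty}e^{-s/2}r_s$ is a proper continuous function on $\hM$, and $|e^{-s}r_s^2-\rho^2|\le Ce^{-s}$. Since $r_s\ge1$, the quantity $e^{-s}r_s^2$ is comparable to $\rho^2+|t|$. Put $\mathcal S=\{\rho=0\}$ and $\mathcal U=\{\rho<\frac12\}\subset\Omega_{R_i}$. The curvature bound follows from $|\Rm_G|\le Cr^{-2}$, and the diameter bound from $\mathcal S\subset\phi_s(\Omega_C)$.

In cone coordinates, put $\Upsilon_t(\rho,y)=\phi_s(e^{s/2}\rho,y)$ for $\rho\ge C\sqrt{|t|}$. The dilation cancels the term $-X$ in $Z$, and $Y$ vanishes in this region. Hence $\partial_t\Upsilon_t=\dd\Upsilon_t(V_t)$, where $|\nabla_{g_C}^mV_t|\le C_m\rho^{-1-m}$ by \eqref{eq:small}. Therefore $\Upsilon_t$ converges locally smoothly, as $t\nearrow0$, to a diffeomorphism $\Upsilon$ from $(0,\infty)\times\Sigma$ onto $\{\rho>0\}$ that preserves $\rho$. By \eqref{eq:apriori} and the expansion of $\hg$,
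\[
 \rho^m|\nabla_{g_C}^m(\Upsilon_t^*g(t)-g_C)|_{g_C}\le C_m\big(\omega(-2\log\rho)+|t|\rho^{-2}\big)\qquad\big(C\sqrt{|t|}\le\rho<\tfrac12\big).
\]
The flow converges locally smoothly on $\mathcal U\setminus\mathcal S$ by the curvature bound. Letting $t\nearrow0$ proves the last assertion.
\end{proof}

\section{Sharp convergence in a fixed gauge}\label{sec:fixed}

We first compare $G(s)$ with an approximate shrinker whose defect is integrable in time. In case (i), put $f_*(s)=f_{\xi(s)}$ and let $\mathfrak d$ be as in \eqref{eq:slaved}. In cases (ii) and (iii), put $f_*=\hf$ and $\mathfrak d=\omega$. In all cases $\mathfrak d\ge ce^{-Cs}$ and $\mathfrak d(s')\le e^{(s'-s)/4}\mathfrak d(s)$ for $s'\ge s\gg1$.

\begin{Lemma}\label{lem:approx}
For large $s$ we have $\mathfrak d(s)+\int_s^\infty\mathfrak d\le C\omega(s)$. For each $m$ there is $\beta$ such that, for large $s$,
\[
 \|\partial_sf_*\|_{m,\beta}+\|Z+\nabla^Gf_*\|_{m,\beta}+\|\Phi(G,f_*)\|_{m,\beta}+\Big|\int(4\pi)^{-n/2}e^{-f_*}\dd V_G-1\Big|\le C\mathfrak d(s).
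\]
\end{Lemma}

\begin{proof}
In cases (ii) and (iii) this follows from \eqref{eq:apriori}. Consider case (i), and put $\gamma=1/(\ell-2)$ and $I(s)=\int_s^\infty\mathfrak d^2$. Since $b=O(|\xi|^2)$, we have $\mathfrak d\le C\omega$. By \eqref{eq:slaved} and the second inequality in \eqref{eq:loj},
\[
 I\le C|E(\xi)-E(0)|+Ce^{-2\eta_0s}\le C|\xi|\,\mathfrak d.
\]
Thus $(1/I)'\ge cs^{2\gamma}$, and $I\le Cs^{-1-2\gamma}$. The Cauchy--Schwarz inequality on dyadic intervals gives $\int_s^\infty\mathfrak d\le Cs^{-\gamma}$.

As $\xi\to0$, the results of Section~\ref{sec:LS} apply at any fixed order after some time $s_1$. Equation \eqref{eq:w} has the form in Lemma~\ref{lem:linear}. By \eqref{eq:N1} and \eqref{eq:slaved}, its source is $\mathcal F$ plus terms of size $O(\mathfrak d)$ in $C^{m,\alpha}_0$. Applying the lemma on $[s_1,s]$ with the rate $s'\mapsto C\mathfrak d(s)e^{s-s'}$ gives $\|w(s)\|_{m,2}\le C_m\mathfrak d(s)$. For the pair $(g_\xi,f_\xi)$ and the field $-W_\xi$, the required bounds follow from \eqref{eq:almost}, Proposition~\ref{prop:gradient} and $|\dot\xi|\le C\mathfrak d$. The bound on $w$ transfers them to $(G,f_*)$ and $Z$.
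\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Rescale so that $\tau_i=1$, and put $f_z(s)=\Theta_s^*f(-e^{-s})$. Let $\eta\in(0,\frac1{100})$ be a constant to be chosen. All times below are large.

\emph{Step 1.} The embedding $\varphi_t\circ\psi$ pulls $\nu_t$ back to $\nu$ \cite[Theorem~1.2]{LYZb}. By \eqref{eq:mass}, the image of a fixed compact set meets $\iota_i(\Omega_{R_i})$. The rescaled scalar curvature is bounded below on this image. Hence $\Theta_s^{-1}\varphi_t\psi(\hp)$ stays bounded.

We use the kernel bounds of \cite[Lemma~6.1]{LYZb}. If $d$ is the distance from an $H_n$-center of $z$ at time $t$, then for every $\eta'>0$,
\[
 f\ge\frac{d^2}{(4+\eta')|t|}-C_{\eta'},\qquad \nu_t\big(d\ge B\sqrt{|t|}\big)\le C_{\eta'}e^{-B^2/(4+\eta')}.
\]
The first bound places the center at bounded rescaled distance from $\varphi_t\psi(\hp)$. On $\mathcal D_s=\Omega_{e^{s/4}}$, the tensor $h$ tends to $0$ uniformly by \eqref{eq:main}. Therefore $u=e^{f_*-f_z}-1$ satisfies
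\begin{equation}\label{eq:rough}
 |u|\le Ce^{\eta r^2}\quad\text{on }\mathcal D_s,\qquad \int_{\mathcal D_s}u\,e^{-f_*}\dd V_G=O(\mathfrak d),
\end{equation}
where the second estimate also uses Lemma~\ref{lem:approx}.

In our gauge the conjugate heat equation is $\partial_sf_z=-\Delta_Gf_z+|\dd f_z|_G^2-\mathrm R_G+\frac n2+Zf_z$. It follows that
\begin{gather*}
 \mathcal Pu:=-\partial_su-\Delta_Gu+(2\nabla^Gf_*+Z)u=-q(1+u),\\
 q=\partial_sf_*-\tr_G\Phi(G,f_*)-(\nabla^Gf_*+Z)f_*.
\end{gather*}
By Lemma~\ref{lem:approx}, $|\mathcal Pu|\le C\mathfrak d\,e^{2\eta r^2}$. On $\mathcal D_s$ the drift is $X+o(1)r$ as $s\to\infty$.

\emph{Step 2.} Put
\[
 \mathcal J(s)=\sup_{s'\ge s}e^{-(s'-s)/4}\sup_{\mathcal D_{s'}}e^{-3\eta r^2}|u(\cdot,s')|.
\]
We claim that $\mathcal J\le C\mathfrak d$. For a fixed large $A_1$, the function $\mathcal Q=e^{(s'-s)/4+2\eta r^2}$ satisfies $\mathcal P\mathcal Q\ge\mathcal Q$ on $\{A_1\le r\le e^{s'/4}\}$. By \eqref{eq:rough}, $\mathfrak d(s)\mathcal Q$ dominates $|u|$ on the outer boundary and for $s'$ sufficiently large. The maximum principle, applied backward in time, gives
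\begin{equation}\label{eq:barrier}
 |u(\cdot,s')|\le C\big(\mathcal J(s)+\mathfrak d(s)\big)e^{(s'-s)/4+2\eta r^2}\quad\text{on }\mathcal D_{s'},\qquad s'\ge s.
\end{equation}

Suppose $\mathcal J(s_k)/\mathfrak d(s_k)\to\infty$. Then $s_k\to\infty$. After increasing $s_k$, we may assume that $e^{-3\eta r^2}|u|\ge\frac12\mathcal J(s_k)$ at some point at time $s_k$. By \eqref{eq:barrier}, these points stay in a compact set. Hence $u(\cdot,s_k+\cdot)/\mathcal J(s_k)$ subconverges to a function $u_\infty$ on $\hM\times[0,\infty)$ with
\[
 -\partial_su_\infty=\Delta_{\hf}u_\infty,\qquad |u_\infty|\le Ce^{s/4+2\eta r^2},\qquad \int u_\infty\,\dd\nu=0,\qquad u_\infty(0)\ne0.
\]
The first nonzero eigenvalue of $-\Delta_{\hf}$ is at least $\frac12$. So $\|u_\infty(0)\|\le e^{-s/2}\|u_\infty(s)\|\to0$, a contradiction. This proves the claim.

Interior estimates on cylinders of size $r^{-1}$, together with \eqref{eq:barrier}, give $[u]_{m+2}\le C\mathfrak d\,e^{3\eta r^2}$ for $r\le e^{s/5}$. Since $\Phi(G,f_z)=\Phi(G,f_*)+\nabla_G^2\log(1+u)$, we obtain
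\begin{equation}\label{eq:Phi}
 [\Phi(G,f_z)]_m\le C\mathfrak d\,e^{3\eta r^2}
\end{equation}
wherever $r\le e^{s/5}$ and the right side is sufficiently small.

\emph{Step 3.} We integrate the equations $\partial_sg^z=2\Phi$ and $\partial_sf^z=\tr\Phi$ by the continuity argument of \cite[Section~6]{LYZb}. Fix $s$, and put $\mathcal A=\{e^{\kappa\hf}\omega(s)\le1\}$. Let $s_1\ge s$ be the least time such that $[\psi^*g^z(s')-\hg]_m\le\frac12$ on $\mathcal A$ for all $s'\ge s_1$. It exists because $\psi^*g^z\to\hg$ locally smoothly.

For $s'\ge s_1$ and $x\in\mathcal A$, comparison of lengths and Step 1 show that the point corresponding to $x$ in the chart $\Theta_{s'}$ has radius at most $C_2r(x)$, with $C_2$ independent of $\eta$. Choose $\eta$ so that $3\eta C_2^2r^2\le\frac\kappa2\hf+C$. On $\mathcal A$ we have $r\le C\sqrt s$ and $\mathfrak d(s')e^{\kappa\hf/2}\le C\omega(s)^{1/2}$, so \eqref{eq:Phi} applies. It gives
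\[
 [\partial_{s'}\psi^*g^z]_m+[\partial_{s'}\psi^*f^z]_m\le C\mathfrak d(s')e^{\kappa\hf/2}\quad\text{on }\mathcal A.
\]
Integrating from infinity and using Lemma~\ref{lem:approx}, we get
\[
 [\psi^*g^z(s_1)-\hg]_m+[\psi^*f^z(s_1)-\hf]_m\le Ce^{\kappa\hf/2}\omega(s_1)\le C\omega(s)^{1/2}<\tfrac14\quad\text{on }\mathcal A.
\]
Hence $s_1=s$, which proves the estimate.

Finally, in case (i), \eqref{eq:LYZ} and the optimality statement of Theorem~\ref{thm:main} show that $1/(\ell-2)\ge\gamma$ for every $\gamma<\vartheta/(1-2\vartheta)$. So in all cases $\omega(s)\le s^{-\vartheta/(1-2\vartheta)}$ for large $s$. Given $c$, the set $\{\hf\le c\log s\}$ lies in $\mathcal A$ once $\kappa$ is small. This proves the last assertion.
\end{proof}

\end{document}
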